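\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\rk}{rk}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\VV}{\mathcal{V}}

\title{\MakeUppercase{An extension theorem for convex geometries and the big-line-big-clique conjecture}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{islands} of a finite point set are its intersections with convex sets. They form the basic example of a convex geometry. We prove that every sufficiently large point set with boundedly many points on each line has an island of any prescribed size that can be enlarged by a single point in arbitrarily many ways. The proof differentiates a scaling limit of two allowable sequences, and so turns an assumption on the order type into information about distances. Two conjectures follow. The first is B\'ar\'any's conjecture that in every large point set in general position some pair of points lies in many empty triangles. The second is the \emph{big-line-big-clique conjecture} of K\'ara, P\'or and Wood: for all $k$ and $\ell$, every sufficiently large finite point set contains $\ell$ collinear points or $k$ pairwise visible points.
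\end{abstract}

\section{Introduction}

A finite point set gives rise to several combinatorial structures, among them its allowable sequence, its convex geometry and its visibility graph. For each of these, deciding whether an abstract structure comes from a point set is complete for the existential theory of the reals~\cite{HM,CH}. A usable characterization is therefore unlikely to exist. One can still ask which substructures \emph{every} large point set has to contain. In this paper we answer two well-known questions of this kind.

Let $P\subset\R^d$ be finite. A subset $Q\subseteq P$ is an \emph{island} if $\conv(Q)\cap P=Q$. The islands are the closed sets of the \emph{convex geometry} of $P$ in the sense of Edelman and Jamison~\cite{EJ}. We call $z\in P\setminus Q$ an \emph{extension} of the island $Q$ if $Q\cup\{z\}$ is an island too. The axioms of a convex geometry give every island other than $P$ at least one extension. Our main result, Theorem~\ref{thm:ext}, says that realizability forces much more:
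\begin{quote}
\emph{For all $m$, $N$ and $\ell$, every sufficiently large finite point set has $\ell$ collinear points or an island with exactly $m$ points and at least $N$ extensions.}
\end{quote}

A planar set is in \emph{general position} if no three of its points are collinear. In such a set the islands with three points are the \emph{empty triangles}. B\'ar\'any conjectured that the largest number of empty triangles with a common edge tends to infinity with the size of the set, see~\cite{BK,BMR}. This is the case $m=2$ of our theorem.

Two points of $P$ \emph{see} each other if the open segment between them contains no point of $P$. This relation defines the \emph{(point) visibility graph} of $P$. In 2005, K\'ara, P\'or and Wood~\cite{KPW} conjectured that every sufficiently large finite planar set has $\ell$ collinear points or a clique of size $k$ in its visibility graph. We prove this for all $k$ and $\ell$ in Theorem~\ref{thm:blbc}. The link to islands is simple. If an island has very many extensions, then one of them lies on no line spanned by the island, and so it sees every point of the island.

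\subsection{Related work and connections}

Allowable sequences were developed by Goodman and Pollack~\cite{GP}. Hoffmann and Merckx~\cite{HM} proved that their realization spaces are universal. They deduced hardness of the realizability problem for convex geometries and of recognizing visibility graphs of polygons with holes. The corresponding result for point visibility graphs is due to Cardinal and Hoffmann~\cite{CH}. We also pass from allowable sequences to convex geometries and visibility, but we obtain obstructions to realizability.

The big-line-big-clique conjecture is trivial for $\ell\le3$. It was proved for $k\le4$ in~\cite{KPW}. Abel et al.~\cite{Abel} proved it for $k=5$ by finding an empty convex pentagon. Empty convex polygons cannot give the general case, because Horton~\cite{Horton} constructed large sets in general position without an empty convex heptagon. Recently Bonnet~\cite{Bonnet} settled the case $k=6$, $\ell=4$. We are not aware of any further case that was known. P\'or and Wood~\cite{PWinf} showed that the conjecture fails for infinite sets. For the related blocking problems see~\cite{Mat,PW,Aloupis}.

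On empty triangles, B\'ar\'any and K\'arolyi~\cite{BK} showed that some pair lies in at least ten of them when the set is large. B\'ar\'any and Valtr~\cite{BV} constructed $n$-point sets in which every pair lies in $O(\sqrt n)$ empty triangles. B\'ar\'any, Marckert and Reitzner~\cite{BMR} confirmed the conjecture for random point sets.

Several ingredients of our proof have predecessors. Indexing the lines between two separated sets by the numbers of points below them is the planar case of the generalized ham-sandwich theorem~\cite{SZ}. Scaling limits of allowable sequences were studied for random sorting networks in~\cite{AHRV}. Our last step, Lemma~\ref{lem:ssw}, adapts the argument with which Solan, Solomon and Weiss~\cite{SSW} answered a question of Gowers on Danzer sets. The main new step is Theorem~\ref{thm:regular}, which supplies the metric information that such an argument needs.

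\subsection{Outline of the paper}

In Section~\ref{sec:allow} we show that a set whose small subsets have few cheap extensions is evenly spaced, in every direction and inside every convex region. In Section~\ref{sec:cg} we show that a large set cannot be this evenly spaced, and we deduce the extension theorem and B\'ar\'any's conjecture. Section~\ref{sec:vis} treats visibility graphs.

Apart from textbook analysis we use only Stepanov's theorem, which is stated where it is needed. The proofs rely on compactness and give no explicit bounds.

\section{Allowable sequences}\label{sec:allow}

In this section we derive a metric property of a point set from a combinatorial one. Let $P\subset\R^2$ be finite, and let $m\ge2$ and $f,L\ge1$ be integers. We write $[n]=\{1,\dots,n\}$.

We call $P$ \emph{$(m,f)$-shielded} if for every $m$-element set $Q\subseteq P$ there are at most $f$ points $z\in P$ with
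\[
 |\conv(Q\cup\{z\})\cap P|\le 30m .
\]

We call $P$ \emph{$L$-regular} if the following holds for every convex set $K$, every non-constant affine function $x\colon\R^2\to\R$ and every integer $n\ge L$. If $x_1\le\dots\le x_{3n}$ are consecutive terms in the sorted list of the values of $x$ on $K\cap P$, taken with multiplicity, then
\begin{equation}\label{eq:regular}
 x_{2n+1}-x_n\le L\,(x_n-x_1).
\end{equation}
In words, the first of three consecutive blocks of $n$ points is never much narrower than its distance to the third.

\begin{theorem}\label{thm:regular}
For all $m$ and $f$ there is an $L$ such that every $(m,f)$-shielded set in general position is $L$-regular.
\end{theorem}

The idea is as follows. Let $A$ and $Z$ be the first and the third block. In a shielded set, the order in which the points of $A$ are seen from $Z$ has to change at a positive rate as the viewpoint moves, and vice versa. If the blocks are far apart, however, then at every place and on every scale we find a stretch on which one of the two orders has an almost frozen initial segment. At a point where the limit is differentiable these two statements contradict each other.

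\subsection{Basics and notation}\label{sub:basics}

Let $0<\eps<1$. Let $A$ and $Z$ be sets of $n$ points each, such that $A\cup Z$ is in general position and has distinct $x$-coordinates. Writing $p=(x_p,y_p)$, assume that
\begin{equation}\label{eq:far}
 -\eps\le x_a\le 0\quad(a\in A),\qquad x_z\ge 1/\eps\quad(z\in Z).
\end{equation}
The \emph{rank} $\rk(p)\in[n]$ numbers the points of $A$ from left to right and those of $Z$ from right to left.

We identify the line $y=\alpha+\beta x$ with the point $(\alpha,\beta)$ of the dual plane, in which the $\alpha$-axis is horizontal. The lines through $a\in A$ and through $z\in Z$ form the dual lines
\[
 a^*\colon\ \alpha=y_a-x_a\beta,\qquad\qquad z^*\colon\ \beta=(y_z-\alpha)/x_z .
\]
Both right-hand sides are $\eps$-Lipschitz. So the lines of $A^*=\{a^*\colon a\in A\}$ are almost vertical and those of $Z^*=\{z^*\colon z\in Z\}$ are almost horizontal. Let $\varphi_i(\beta)$ be the $i$-th smallest of the numbers $y_a-x_a\beta$, and let $\psi_j(\alpha)$ be the $j$-th smallest of the numbers $(y_z-\alpha)/x_z$. These functions are $\eps$-Lipschitz as well.

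Since $\varphi_i\circ\psi_j$ is a contraction, the curves $\alpha=\varphi_i(\beta)$ and $\beta=\psi_j(\alpha)$ have exactly one common point $\lambda_{ij}$. By general position, the line $\lambda_{ij}$ contains exactly one point $a_{ij}\in A$ and exactly one point $z_{ij}\in Z$. It has $i$ points of $A$ and $j$ points of $Z$ on or below it. We denote the set of these $i$ points of $A$ by $A_{ij}$, and we call $(i,j)$ the \emph{cell} in column $i$ and row $j$.

Along the graph of any $\eps$-Lipschitz function $\beta(\alpha)$, the quantity $\alpha+\beta x_a-y_a$ increases strictly from $-\infty$ to $\infty$. So each point of $A$ passes from above the line to below it exactly once. Applied to $\psi_j$, this gives
\begin{equation}\label{eq:nested}
 A_{ij}=\{a_{1j},\dots,a_{ij}\}.
\end{equation}
In the same way, $z_{i1},\dots,z_{in}$ lists every point of $Z$ once, and the slope of $\lambda_{ij}$ increases with $j$.

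For a non-vertical line $\lambda$, let $U(\lambda)$ be $n^{-2}$ times the sum of the ranks of the points of $A$ on or below $\lambda$. Put $U_{ij}=U(\lambda_{ij})$. We call the cell $(i,j)$ with $j<n$ a \emph{change} if $A_{ij}\ne A_{i,j+1}$. A change is \emph{$\delta$-light} if $U_{i,j+1}-U_{ij}\le\delta/n$.

\begin{lemma}\label{lem:U}
The following statements hold.
\begin{enumerate}
\item $0\le U_{i+1,j}-U_{ij}\le 1/n$ and $U_{ij}\le U_{i,j+1}$.
\item For every $\delta>0$ there are at most $\delta n^2$ changes that are $\delta$-light.
\item If a line $\lambda$ avoids $A\cup Z$ and has $i$ points of $A$ and $j$ points of $Z$ below it, where $1\le i,j<n$, then $U_{ij}\le U(\lambda)\le U_{i,j+1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The bounds on $U_{i+1,j}-U_{ij}$ follow from~\eqref{eq:nested}. Order $A$ by $y_a-x_a\beta$ and let $\beta$ increase. The resulting sequence of permutations is the \emph{allowable sequence} of $A$. Every pair is switched once, at adjacent positions, and the point of larger rank moves towards the front.

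Let $S_i(\beta)$ be the sum of the ranks of the first $i$ points. It is defined except at the switches of positions $i$ and $i+1$. Such a switch increases it by the difference of the two ranks, and nothing else affects it. A line of slope $\beta$ with exactly $i$ points of $A$ on or below it has $U=S_i(\beta)/n^2$. This gives $U_{ij}\le U_{i,j+1}$.

A $\delta$-light change $(i,j)$ requires a switch of positions $i$ and $i+1$, at a slope strictly between those of $\lambda_{ij}$ and $\lambda_{i,j+1}$, of two points whose ranks differ by at most $\delta n$. Different changes require different switches, and there are at most $\delta n^2$ such pairs of points.

For the third statement, note that $\lambda$ lies on the graph of a convex combination of $\psi_j$ and $\psi_{j+1}$. Follow this graph with decreasing $\alpha$ until the line first meets a point of $A$. The set of points of $A$ on or below the line stays the same. We arrive on the curve $\alpha=\varphi_i(\beta)$ between $\lambda_{ij}$ and $\lambda_{i,j+1}$, so the monotonicity of $S_i$ proves the claim.
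\end{proof}

We define $V(\lambda)$ and $V_{ij}$ in the same way from $Z$. Order $Z$ by $(y_z-\alpha)/x_z$ and let $\alpha$ increase. Again every pair is switched once, and the point of larger rank moves towards the front. So Lemma~\ref{lem:U} holds for $V$, with the roles of $A$ and $Z$, of $\alpha$ and $\beta$, and of columns and rows exchanged. This symmetry applies to all arguments below.

\subsection{Shielded sets are regular}

Suppose that Theorem~\ref{thm:regular} fails for some $m$ and $f$. For each $L\ge2$ take an $(m,f)$-shielded set $P$ in general position that violates~\eqref{eq:regular}. The violation survives a small perturbation of $x$, so we may assume that $x$ is injective on $P$ and is the first coordinate. Let $A$, $Y$, $Z$ be the three blocks of $n$ points, from left to right. Their union is an island of $P$. After translating and scaling, \eqref{eq:far} holds with $\eps=L^{-1/2}$. We thus have a sequence of configurations with $n\to\infty$ and $\eps\to0$. The notation $o(1)$ refers to this sequence.

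For $(u,v)\in[0,1]^2$ put $U^{(n)}(u,v)=U_{\lceil un\rceil,\lceil vn\rceil}$, reading an index $0$ as $1$. By Lemma~\ref{lem:U} and a diagonal argument, we can pass to a subsequence along which $U^{(n)}(u,v)$ converges, uniformly in $u$, for every rational $v$. Call the limit $\UU(u,v)$, and extend it to irrational $v$ by taking the supremum over smaller rationals. The function $\UU$ is non-decreasing in both variables and $1$-Lipschitz in $u$. Symmetrically, the numbers $V_{ij}$ give a function $\VV$ that is non-decreasing in both variables and $1$-Lipschitz in $v$.

Stepanov's theorem~\cite[3.1.9]{Federer} says that a real function $F$ on an open subset of $\R^2$ is differentiable at almost every point $w$ with
\[
 \limsup_{w'\to w}\frac{|F(w')-F(w)|}{|w'-w|}<\infty .
\]
By monotonicity, $\partial_v\UU$ exists and is finite almost everywhere. At such a point the condition holds, because $\UU$ is Lipschitz in $u$. Hence $\UU$ is differentiable almost everywhere, and so is $\VV$.

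\begin{lemma}\label{lem:positive}
Each of the sets $\{\partial_v\UU=0\}$ and $\{\partial_u\VV=0\}$ has measure at most $1/10$.
\end{lemma}

\begin{proof}
By symmetry we treat only the first set. Let $\mu$ be its measure.

\emph{Good cells.} Consider a cell $(i,j)$ with $2\le i\le n-m+1$, and let $z=z_{ij}$. For each $t\in[n]$ there is one row $j_t$ with $z_{t,j_t}=z$. As $t$ increases, the lines $\lambda_{t,j_t}$ rotate about $z$ and meet the points of $A$ in radial order. Let $W$ be the closed double wedge that is swept from $t=i$ to $t=i+m-1$, and let
\[
 Q(i,j)=\{a_{t,j_t}\colon i\le t\le i+m-1\}.
\]
Call the cell \emph{good} if $W$ contains fewer than $30m$ points of $(A\cup Y\cup Z)\setminus\{z\}$.

For a fixed $z$, every other point lies in $W$ for at most $m$ values of $i$. So at most $3nm/(30m)=n/10$ values of $i$ fail this test. Hence all but at most $(1/10+o(1))n^2$ cells are good. A good cell satisfies
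\begin{equation}\label{eq:good}
 |\conv(Q(i,j)\cup\{z\})\cap P|\le30m
 \qquad\text{and}\qquad
 |j_t-j|<30m\quad(i\le t\le i+m-1).
\end{equation}
The first inequality holds because the convex hull lies in $W$ and $A\cup Y\cup Z$ is an island. The second holds because only points in $W$ change sides during the rotation.

\emph{Runs.} For an interval $J$ of rows, call $\{i\}\times J$ a \emph{run} if for each $t$ with $i-1\le t\le i+m-1$ the set $A_{tj}$ is the same for all $j\in J$. We claim that a run contains at most $f+60m$ good cells.

By~\eqref{eq:nested}, the points $a_{tj}$ with $i\le t\le i+m-1$ do not depend on $j\in J$. Let $Q$ be the set of these $m$ points. Discard the first and the last $30m$ rows of $J$. By~\eqref{eq:good}, every remaining good cell has $Q(i,j)=Q$, and its point $z_{ij}$ satisfies $|\conv(Q\cup\{z_{ij}\})\cap P|\le30m$. The points $z_{ij}$ in one column are distinct. As $P$ is shielded, there are at most $f$ such cells.

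\emph{Counting runs.} Fix $\delta>0$. For an integer $h$, cut $[0,1]$ into the intervals $I_c=[(c-1)/h,c/h]$ with $c\in[h]$. Call the segment $\{u\}\times I_c$ \emph{quiet} if $\UU$ increases by at most $\delta^2/h$ along it. A point with $\partial_v\UU=0$ lies on a quiet segment for all large $h$. So we can fix $h$ such that the quiet segments cover measure at least $\mu-\delta$.

Let $J_c$ consist of the rows $j$ with $\lceil(c-1)n/h\rceil<j\le\lceil cn/h\rceil$. Call $\{i\}\times J_c$ a \emph{quiet piece} if $2\le i\le n-m+1$ and $i=\lceil un\rceil$ for some quiet segment $\{u\}\times I_c$. There are at most $hn$ quiet pieces, and they cover at least $(\mu-\delta-o(1))n^2$ cells.

We cut each quiet piece $\{i\}\times J_c$ into runs, at the changes in the $m+1$ columns $i-1,\dots,i+m-1$. By uniform convergence and Lemma~\ref{lem:U}, in each of these columns $U$ increases by at most $\delta^2/h+o(1)$ over $J_c$. So each of them has at most $(\delta/h+o(1))n$ changes within $J_c$ that are not $\delta$-light. Over all quiet pieces, such changes cause at most $((m+1)\delta+o(1))n^2$ cuts. The $\delta$-light changes cause at most $(m+1)\delta n^2$ further cuts, by Lemma~\ref{lem:U}. We therefore obtain at most $(2(m+1)\delta+o(1))n^2$ runs. Counting the cells in the quiet pieces gives
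\[
 \mu-\delta\le \tfrac1{10}+2(m+1)(f+60m)\,\delta .
\]
Since $\delta$ was arbitrary, $\mu\le1/10$.
\end{proof}

The next lemma is the place where we use $\eps\to0$.

\begin{lemma}\label{lem:barrier}
There is no point $w\in(0,1)^2$ at which $\UU$ and $\VV$ are differentiable and both $\partial_v\UU$ and $\partial_u\VV$ are positive.
\end{lemma}

\begin{proof}
Suppose that both derivatives are at least $c>0$ at $w=(u,v)$. All squares in this proof are axis-parallel, and the radius of a square is half its side length. Let $T$ be the affine function tangent to $\UU$ at $w$. Fix $r>0$ so small that the square of radius $4r$ about $w$ lies in $(0,1)^2$ and that $|\UU-T|\le cr/10$ on it. We require the same of $\VV$ and its tangent. The function $U^{(n)}$ is monotone in $v$ and converges uniformly on any finite set of rational horizontal lines. Hence, for large $n$,
\begin{equation}\label{eq:tangent}
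 |U^{(n)}-T|\le cr/8\quad\text{on the square of radius $3r$ about $w$,}
\end{equation}
and likewise for $V$.

Let $s=2\lfloor rn/2\rfloor$ and let $(\alpha_0,\beta_0)=\lambda_{\lceil un\rceil,\lceil vn\rceil}$. In the dual plane, let $B$ be the smallest closed square with center $(\alpha_0,\beta_0)$ that meets at least $s$ lines of $A^*$ or at least $s$ lines of $Z^*$. Let $\rho>0$ be its radius. The interior of $B$ meets fewer than $s$ lines of each family. By symmetry we assume that $B$ meets at least $s$ lines of $Z^*$.

For $|t|\le\rho/2$ consider the vertical segment
\[
 \sigma_t=\{\alpha_0+t\}\times[\beta_0-2\rho,\beta_0+2\rho].
\]
Once $\eps<1/4$, every line of $Z^*$ that meets $B$ also meets $\sigma_t$, and every line of $A^*$ that meets $\sigma_t$ also meets the interior of $B$. A line of $A^*$ meets $\sigma_t$ only for $t$ in an interval of length at most $4\eps\rho$. By averaging, there is a $t$ for which at most $4\eps s$ lines of $A^*$ meet $\sigma_t$. We choose it such that $\sigma_t$ contains no crossing of two dual lines and the midpoint $\lambda$ of $\sigma_t$ lies on no dual line.

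One half of $\sigma_t$ meets at least $s/2$ lines of $Z^*$. So there is $\lambda'\in\sigma_t$, on no dual line, such that the segment from $\lambda$ to $\lambda'$ crosses exactly $s/2$ lines of $Z^*$. It crosses at most $4\eps s$ lines of $A^*$, and therefore
\begin{equation}\label{eq:frozen}
 |U(\lambda)-U(\lambda')|\le 4\eps s/n=o(1).
\end{equation}

Let $i$ and $j$ be the numbers of points of $A$ and of $Z$ below $\lambda$, and define $i'$ and $j'$ from $\lambda'$. The segment from $(\alpha_0,\beta_0)$ to $\lambda$ lies in the interior of $B$. Thus $|i-\lceil un\rceil|\le s$ and $|j-\lceil vn\rceil|\le s$. Moreover, $|i'-i|\le4\eps s$ and $|j'-j|=s/2$. We can therefore combine~\eqref{eq:tangent} with the third part of Lemma~\ref{lem:U}, and get
\[
 |U(\lambda)-U(\lambda')|\ \ge\ \Bigl|T\Bigl(\frac in,\frac jn\Bigr)-T\Bigl(\frac{i'}n,\frac{j'}n\Bigr)\Bigr|-\frac{cr}4-o(1)\ \ge\ \frac{cr}4-o(1).
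\]
This contradicts~\eqref{eq:frozen}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:regular}]
If the theorem fails, we obtain the functions $\UU$ and $\VV$ above. They are non-decreasing and differentiable almost everywhere. By Lemma~\ref{lem:positive}, both $\partial_v\UU$ and $\partial_u\VV$ are positive on a set of measure at least $4/5$. This contradicts Lemma~\ref{lem:barrier}.
\end{proof}

\section{Finite convex geometries}\label{sec:cg}

In this section we use Theorem~\ref{thm:regular} to prove the extension theorem.

\begin{theorem}\label{thm:ext}
For all integers $m,N,\ell\ge2$ there is an $n_0$ with the following property. Every finite set of at least $n_0$ points in $\R^d$, for any $d$, has $\ell$ collinear points or an island with exactly $m$ points and at least $N$ extensions.
\end{theorem}

Taking $m=d$ and $\ell=3$ gives B\'ar\'any's conjecture, which is the case $d=2$ below, and its analogue in every dimension.

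\begin{corollary}\label{cor:barany}
Fix $d\ge2$ and $N$. Every sufficiently large finite set $P\subset\R^d$ with no $d+1$ points on a hyperplane contains $d$ points that span a common facet of $N$ empty $d$-simplices with vertices in $P$.
\end{corollary}

\subsection{Preliminaries}

We first show that a counterexample to Theorem~\ref{thm:ext} yields a shielded set.

\begin{lemma}\label{lem:shielded}
For all $m,N,\ell$ there is an $f$ with the following property. Let $P\subset\R^2$ be finite with no $\ell$ collinear points, and let every island with $m$ points have fewer than $N$ extensions. Then every sufficiently small perturbation of $P$ is $(m,f)$-shielded.
\end{lemma}

\begin{proof}
Let $M=30m+(m+1)\ell$. Consider an island $R$ with $m\le|R|\le M$ and an extension $z$ of $R$. Since $z\notin\conv(R)$, there is a linear function that is injective on $P$ and is larger at $z$ than on $R$. Let $Q$ consist of the $m$ points of $R$ with the largest values. Then $Q$ and $Q\cup\{z\}$ are the intersections of the islands $R$ and $R\cup\{z\}$ with a halfplane. So $Q$ is an island and $z$ is an extension of it. It follows that $R$ has fewer than $2^MN$ extensions.

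If $R\subsetneq R'$ are islands, then $R$ has an extension in $R'$. Indeed, we can take $z\in R'\setminus R$ for which $\conv(R\cup\{z\})$ is minimal under inclusion. Now let $Q\subseteq P$ be any set of $m$ points. Each island with at most $M$ points that contains $Q$ is reached from $\conv(Q)\cap P$ by at most $M$ successive extensions. So there are at most $(2^MN)^M$ such islands. Hence at most $f=M(2^MN)^M$ points $z$ satisfy $|\conv(Q\cup\{z\})\cap P|\le M$.

Finally, the boundary of $\conv(Q\cup\{z\})$ lies on at most $m+1$ lines, so it contains at most $(m+1)\ell$ points of $P$. Interior points stay interior under a small perturbation. Thus a hull that contains at most $30m$ points after the perturbation contained at most $M$ points before it.
\end{proof}

We use regularity only through the following two consequences.

\begin{lemma}\label{lem:strips}
Let $P$ be $L$-regular and let $K$ be convex.
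\begin{enumerate}
\item Let $n\ge L$ and $|K\cap P|\ge5n$. If a closed strip of width $w$ contains at least $n$ points of $K\cap P$, then a parallel closed strip of width $(L+1)w$ contains at least $2n$ of them.
\item For every $\Lambda>0$ there is a $g=g(\Lambda)$, depending only on $\Lambda$ and $L$, such that the following is impossible for an affine function $x$: the set $K\cap P$ has at least $g$ points with $-\Lambda\le x\le0$, no point with $0<x<1$, and at least $g$ points with $x\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part, sort $K\cap P$ across the strip and take $n$ consecutive points in the strip. After reversing the order if necessary, at least $2n$ points follow them. Then~\eqref{eq:regular} gives $x_{2n+1}-x_1\le(L+1)w$.

For the second part, take an integer $h>\Lambda L$ and put $g=2^hL$. Let $\xi_1\ge\xi_2\ge\cdots$ be the non-positive values of $x$ on $K\cap P$. For $n=2^iL$ with $0\le i<h$, apply~\eqref{eq:regular} to $\xi_{2n},\dots,\xi_1$ followed by the $n$ smallest positive values. This gives $\xi_{n+1}-\xi_{2n}\ge1/L$. Summing over $i$ yields $\xi_1-\xi_g\ge h/L>\Lambda$, a contradiction.
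\end{proof}

\subsection{Regular sets are small}

\begin{proposition}\label{prop:small}
For every $L$, the $L$-regular sets in general position have bounded size.
\end{proposition}

Suppose that $P_1,P_2,\dots$ are $L$-regular sets in general position with $|P_\nu|\to\infty$. Regularity is invariant under affine transformations. We first choose coordinates in which the sets become dense in a disc. Then we magnify them until single points are visible, and show that the limit cannot exist.

\begin{lemma}\label{lem:disc}
After applying affine transformations and passing to a subsequence, there is a disc $D$ centered at the origin such that $|O\cap P_\nu|\to\infty$ for every non-empty open set $O\subseteq D$.
\end{lemma}

\begin{proof}
Let $P=P_\nu$ and $t=\lfloor|P|/20\rfloor$. We may assume $t\ge\max(L,3)$. The narrowest vertical strip with at least $t$ points of $P$ has positive width, which we scale to $1$. Three applications of the first part of Lemma~\ref{lem:strips} give a vertical strip $H$ of width $(L+1)^3$ with at least $8t$ points.

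Among the strips $\alpha\le y-\beta x\le\alpha+w$ with at least $t$ points of $H\cap P$, take one with minimal $w$. The minimum is attained, and it is positive by general position. By an affine transformation that preserves $x$, we make this strip horizontal with $w=1$. Lemma~\ref{lem:strips} with $K=H$ now shows that, after a translation, the rectangle
\[
 R=[0,(L+1)^3]\times[0,L+1]
\]
contains at least $2t$ points of $P$. By the two minimal choices, every line lies in an open strip, independent of $\nu$, that contains fewer than $t$ of these points.

Pass to a subsequence such that, for each open rectangle with rational corners, the number of points of $P_\nu$ in it is bounded or tends to infinity. Let $S$ be the set of points $p$ such that $|O\cap P_\nu|\to\infty$ for all neighborhoods $O$ of $p$. A point outside $S$ has a neighborhood with a bounded number of points of $P_\nu$. So every compact set with an unbounded number of points meets $S$. Applying this to $R$ minus an open strip, we see that $S$ is not contained in a line.

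It remains to show that $S$ is convex, since it then contains a disc. Suppose that $p,q\in S$ and that some point between them is not in $S$. Let $K$ be a sufficiently thin rectangle that is parallel to the segment $pq$ and contains it in its interior. Then a fixed slice of $K$ of positive length between $p$ and $q$ contains a bounded number of points of $P_\nu$. For each $\nu$, it therefore contains an empty slice whose length is bounded below independently of $\nu$. The numbers of points of $K\cap P_\nu$ on both sides of the empty slice tend to infinity, and $K$ is bounded. This contradicts the second part of Lemma~\ref{lem:strips}.
\end{proof}

An \emph{ellipse} is a non-degenerate affine image of the closed unit disc. We write $\Lambda E$ for the ellipse $E$ scaled by the factor $\Lambda$ about its own center. Points of a multiset are always counted with multiplicity.

\begin{lemma}\label{lem:limit}
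There are integers $s(\Lambda)\ge2$, for $\Lambda\ge1$, and a locally finite multiset $X$ in $\R^2$ with at least $s(4)$ points, such that
\begin{equation}\label{eq:ellipse}
\text{if an ellipse $E$ misses $X$, then the interior of $\Lambda E$ has fewer than $s(\Lambda)$ points of $X$.}
\end{equation}
\end{lemma}

\begin{proof}
Cover the disc of radius $\Lambda$ by $b(\Lambda)$ discs of radius $1/10$ whose centers lie in it, and put $s(\Lambda)=b(\Lambda)g(\Lambda)$. Let $s=s(4)$. Let $r_\nu$ be the radius of the smallest closed disc about the origin with at least $s$ points of $P_\nu$. Then $r_\nu>0$, and $r_\nu\to0$ by Lemma~\ref{lem:disc}. Put $X_\nu=r_\nu^{-1}P_\nu$.

Take any fixed cone with non-empty interior and arbitrary apex, and remove a bounded set from it. The number of points of $X_\nu$ in the remainder tends to infinity. Indeed, for large $\nu$, the remainder multiplied by $r_\nu$ contains a fixed open subset of $D$.

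We claim that, for every fixed ellipse $E$, every fixed $\Lambda$ and all large $\nu$,
\begin{equation}\label{eq:finite}
 E\cap X_\nu=\emptyset\quad\Longrightarrow\quad|\Lambda E\cap X_\nu|<s(\Lambda).
\end{equation}
Choose affine coordinates in which $E$ is the unit disc. If~\eqref{eq:finite} fails infinitely often, then one of the covering discs $B$ contains at least $g(\Lambda)$ points for infinitely many $\nu$ for which $E$ is empty. After a rotation, the center of $B$ is $(-e,0)$ with $9/10\le e\le\Lambda$. Consider the convex set
\[
 K=B+\{(x,y)\colon|y|\le x/(10\Lambda)\}.
\]
Its points with $|x|\le1/2$ satisfy $|y|\le3/10$, so this part of $K$ lies in $E$ and is empty. The part with $-\Lambda-1/2\le x\le-1/2$ contains $B$. The part with $x\ge1/2$ contains at least $g(\Lambda)$ points for large $\nu$, by the remark on cones. This contradicts the second part of Lemma~\ref{lem:strips} for the function $x+1/2$, and proves~\eqref{eq:finite}.

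Return to the coordinates in which $X_\nu$ was defined. The open unit disc has fewer than $s$ points of $X_\nu$, so one of $s$ fixed disjoint discs in it is empty. By~\eqref{eq:finite}, the number of points of $X_\nu$ in any bounded set is then bounded. Hence a subsequence converges locally to a locally finite multiset $X$, which has at least $s$ points in the closed unit disc. An ellipse that misses $X$ misses $X_\nu$ for all large $\nu$. A bounded open set contains at least as many points of $X_\nu$ as of $X$ for all large $\nu$. Thus~\eqref{eq:finite} implies~\eqref{eq:ellipse}.
\end{proof}

Property~\eqref{eq:ellipse} does not depend on the affine coordinates. This allows us to contract a cluster of points together with one further point, again and again, as in~\cite{SSW}.

\begin{lemma}\label{lem:ssw}
No locally finite multiset $X$ with at least $s=s(4)$ points satisfies~\eqref{eq:ellipse}.
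\end{lemma}

\begin{proof}
Suppose that $X$ does. Given affine coordinates, let $E(\Lambda,w)$ be the ellipse $x^2/\Lambda^2+y^2/w^2\le1$. We first prove the following.
\begin{quote}
$(*)$ For every $\Lambda\ge1$ there is a $w\in(0,1)$ such that, in all affine coordinates in which the open unit disc has fewer than $s$ points of $X$, the ellipse $E(\Lambda,w)$ has fewer than $s$ points of $X$.
\end{quote}
The open unit disc contains $s$ disjoint closed discs of radius $1/(2s)$, and one of them misses $X$. By~\eqref{eq:ellipse}, the disc of radius $\Lambda+3$ about the origin has fewer than $C$ points, where $C$ is the value of the function $s(\cdot)$ at $2s\cdot(\Lambda+5)$. Put $w=4^{-C}$, and suppose that $E(\Lambda,w)$ has at least $s$ points. For $t\ge w$ let $F_t=E(\Lambda,t)+(0,2t)$. The interior of $4F_t$ contains $E(\Lambda,w)$, so $F_t$ meets $X$ by~\eqref{eq:ellipse}. For $t=w,4w,\dots,4^Cw$ these ellipses are disjoint and lie in the disc of radius $\Lambda+3$. This contradiction proves $(*)$.

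Now we show by induction on $j=0,\dots,s$ that for every $\eta\in(0,1)$ there is an ellipse $E$ with fewer than $s$ points in its interior and at least $j$ points in $\eta E$. For $j=s$ this is absurd, which will prove the lemma. For $j=0$ any ellipse that misses $X$ will do.

Assume the statement for some $j<s$, and let $\eta$ be given. Take $w$ from $(*)$ for $\Lambda=2/\eta$, and take $E$ from the induction hypothesis for $\eta w$. Enlarge $E$ about its center until it first contains at least $s$ points. It still has fewer than $s$ points in its interior, and $\eta wE$ still contains $j$ points. Select $j$ of these, and one further member $p$ of the multiset $X\cap E$.

Choose coordinates in which $E$ is the unit disc and $p$ lies on the $x$-axis. By $(*)$, the ellipse $E'=E(\Lambda,w)$ has fewer than $s$ points. The ellipse $\eta E'=E(2,\eta w)$ contains both $p$ and the disc $\eta wE$. So it contains at least $j+1$ points.
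\end{proof}

Lemmas~\ref{lem:limit} and~\ref{lem:ssw} contradict each other. Hence the sequence $(P_\nu)$ does not exist, and Proposition~\ref{prop:small} is proved.

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
The case $d=1$ is trivial. For $d>2$, a generic projection to the plane is injective on the set and creates no new collinear triples, and the preimage of an island is an island. So it suffices to consider $P\subset\R^2$.

Suppose that $P$ has no $\ell$ collinear points and no island with $m$ points and at least $N$ extensions. By Lemma~\ref{lem:shielded}, a small perturbation of $P$ into general position is $(m,f)$-shielded. By Theorem~\ref{thm:regular} it is $L$-regular. Here $f$ and $L$ depend only on $m$, $N$ and $\ell$. Proposition~\ref{prop:small} now bounds $|P|$.
\end{proof}

\section{Point visibility graphs}\label{sec:vis}

In this section we deduce the big-line-big-clique conjecture.

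\begin{theorem}\label{thm:blbc}
For all $k\ge1$ and $\ell\ge2$ there is an $n(k,\ell)$ such that every finite set of at least $n(k,\ell)$ points in the plane, or in any $\R^d$, contains $\ell$ collinear points or $k$ points that pairwise see each other.
\end{theorem}

\begin{proof}
We use induction on $k$. The case $k=1$ is trivial. For $k\ge2$ let $m=\max(2,n(k-1,\ell))$ and $N=\ell\binom m2$, and let $n(k,\ell)$ be the number $n_0$ of Theorem~\ref{thm:ext}.

Let $P$ have at least $n(k,\ell)$ points and no $\ell$ collinear points. Then $P$ has an island $Q$ with $m$ points and at least $N$ extensions. By induction, $Q$ contains $k-1$ points that pairwise see each other in $Q$. As $Q$ is an island, they also see each other in $P$.

The lines spanned by $Q$ contain fewer than $N$ points of $P$ in total. So some extension $z$ lies on none of them. Let $q\in Q$. A point of $P$ on the open segment $zq$ would belong to the island $Q\cup\{z\}$, hence to $Q$. Then $z$ would lie on a line spanned by $Q$. Thus $z$ sees every point of $Q$, and we have found $k$ pairwise visible points.
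\end{proof}

In particular, point sets with no $\ell$ collinear points and a $k$-colorable visibility graph have bounded size. This also settles a conjecture of Aloupis et al.~\cite{Aloupis}. They call a finite planar set \emph{$k$-blocked} if it has a coloring with $k$ colors in which two points see each other exactly when their colors differ.

\begin{corollary}
For every $k$, the $k$-blocked point sets have bounded size.
\end{corollary}

\begin{proof}
Suppose that $p_1,p_2,p_3,p_4$ are consecutive points on a line. Then $p_3$ and $p_4$ both have the color of $p_1$, although they see each other. So a $k$-blocked set has no four collinear points. It also has no $k+1$ pairwise visible points. Hence it has fewer than $n(k+1,4)$ points.
\end{proof}

We do not know how fast $n(k,\ell)$ grows. We also do not settle the conjecture that blocking all pairs of $n$ points in general position needs a superlinear number of additional points~\cite{Mat,PW}.

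\end{document}
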